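\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Sobolev and Schauder regularity]{Sobolev and Schauder regularity of solutions to parabolic Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior regularity of the second derivatives of viscosity solutions to
$$u_t=b(x,t)\,(\det D^2u)^p,\qquad p>0,$$
with no assumption on $b_t$ and no bounds on $u_t$. Inside a section, and wherever $u$ has separated from its initial data, the Hessian is in $L^{1+\eps}$ if $b$ is measurable and lies between positive constants, in every $L^q$ if $b$ is continuous, and in $C^\al$ if $b$ is $C^\al$. The $L^{1+\eps}$ estimate holds for arbitrary initial data, across flat sides, if and only if $p\le\frac1{n-1}$.
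\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the second derivatives of viscosity solutions of
\begin{equation}\label{eq}
u_t=b(x,t)\,(\det D^2u)^p,\qquad 0<\la\le b\le\La,
\end{equation}
where $p>0$ and $u$ is convex in $x\in\R^n$ and nondecreasing in $t$.

The main example is the motion of a convex hypersurface by the $p$-th power of its Gauss curvature, whose local graphs solve \eqref{eq}. For $p>1/n$ parts of the hypersurface can stay at rest for some time, and solutions need not be smooth. Andrews \cite{A1} proved $C^{1,1}$ regularity for $n=2$, $p=1$. For nondegenerate flat sides see \cite{HWZ} and the references there. For closed hypersurfaces and $p=1$, smoothness at the points that have moved is derived in \cite{CCD} from Chow's Harnack inequality \cite{Ch}, a global estimate obtained by differentiating the equation.

For the elliptic equation $\det D^2w=f$, $\la\le f\le\La$, the interior theory of strictly convex solutions is well established. Caffarelli \cite{C} proved that they are $W^{2,q}$ for every $q$ if $f$ is continuous, and $C^{2,\al}$ if $f$ is $C^\al$. For measurable $f$ they are $W^{2,1}$ by De Philippis and Figalli \cite{DF}, and $W^{2,1+\eps}$ by De Philippis, Figalli and Savin \cite{DFS} and Schmidt \cite{Sc}.

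These theorems can be applied on time slices only if $u_t$ lies between positive constants, and such bounds are normally found by differentiating the equation in $t$. Thus Guti\'errez and Huang \cite{GH} proved $W^{2,q}$ estimates for $-v_t\det D^2v=f$ under a growth condition on $f_t$. Huang and Lu \cite{HL} treated an equation with $p=1/n$ under nondegeneracy conditions on the data, and Zhou and Zhu \cite{ZZ} studied boundary value problems with smooth data.

The theory of \eqref{eq} without such assumptions was started by Daskalopoulos and Savin \cite{DS}. They showed that a solution in $\om\times[0,T]$ is strictly convex in $x$, strictly increasing in $t$, and $C^{1,\al}$ in $x$ in the set
\begin{equation}\label{moving}
\{(x,t):\ u(x,0)<u(x,t)<\min_{\partial\om}u(\cdot,0)\}.
\end{equation}
They also proved $C^{1,\al}$ regularity at points that have not moved, if $p<\frac1{n-2}$ or if the initial data is $C^{1,\beta}$.

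Our first theorem gives the parabolic form of all three elliptic results. It applies in particular in the interior of \eqref{moving}.

\begin{thm}\label{thm1}
Let $u$ be a viscosity solution of \eqref{eq} in an open subset of $\R^{n+1}$, strictly convex in $x$ and strictly increasing in $t$.

a) $u_t\in L^{1+1/p}_{loc}$ and $D^2u\in L^{1+\eps}_{loc}$, where $\eps>0$ depends only on $n,p,\la,\La$.

b) If $b$ is continuous, then $u_t$, $1/u_t$, $D^2u$ and $(D^2u)^{-1}$ are in $L^q_{loc}$ for all $q<\infty$.

c) If $b\in C^{\al,\al/2}$ with $0<\al<1$, then $u\in C^{2+\al,1+\al/2}_{loc}$ and $D^2u>0$.
\end{thm}

The derivatives are distributional, so the absence of singular parts is included in the statement. For H\"older continuous $b$, part c) identifies the regular set: near a point where $u<\min_{\partial\om}u(\cdot,0)$, the solution is classical with $D^2u>0$ exactly when that point has moved. In a) one cannot have all exponents, as is seen from $u=w+t$ with $w$ one of the examples in \cite{Wx}.

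The Sobolev estimate also holds across the boundary of the part at rest. We state it for solutions in $\om\times[0,T]$, with $\om$ convex, normalized so that
\begin{equation}\label{H}
u\ge0,\qquad u\ge10n\ \text{ on }\partial\om,\qquad |Du|\le L,\quad \om\subset B_L,\quad T\le L.
\end{equation}

\begin{thm}\label{thm2}
Let $u$ be a viscosity solution of \eqref{eq} satisfying \eqref{H}. There are $\eps>0$, depending only on $n,p,\la,\La$, and $C(L)$, depending also on $L$, for which the following hold.

a) If $(n-1)p\le1$, then
$$\int_{\{u<1\}}|D^2u|^{1+\eps}\,dx\,dt\le C(L).$$

b) For every $p>0$ and every unit vector $e$ with $u_{ee}(\cdot,0)\in L^{1+\eps}(\om)$,
$$\int_{\{u<1\}}u_{ee}^{1+\eps}\,dx\,dt\le C(L)\Big(1+\int_\om u_{ee}(x,0)^{1+\eps}\,dx\Big).$$
\end{thm}

The range in a) is sharp, already for the Gauss curvature flow with exponent $p$ (see Proposition \ref{example}).

The Legendre transform carries our results over to negative powers. For $p=1$ the next statement concerns the equation of \cite{GH}, with no condition on $f_t$.

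\begin{cor}\label{cor}
Let $v$ be a viscosity solution of $-v_t(\det D^2v)^p=f>0$, strictly convex in space and strictly decreasing in time. If $f$ is continuous, then $v_t,D^2v\in L^q_{loc}$ for all $q<\infty$. If $f\in C^{\al,\al/2}$, then $v\in C^{2+\al,1+\al/2}_{loc}$.
\end{cor}

The main obstacle is that a slowly moving region can be overrun by a much faster front. The time in which $u$ rose by $h$ may then be far longer than the time it needs to rise by a further $h$. So the normalized solutions do not form a compact family, and the engulfing property used in \cite{DF,DFS,Sc} is not available.

For measurable $b$ we aim, as those papers do, at a reverse weak type inequality for $u_{ee}$. We obtain it from a Whitney decomposition of the range of $t\mapsto u(x,t)$, which shows that the two times are comparable at most of the relevant points. For continuous $b$ we prove a local Harnack inequality that requires no differentiation of the equation. It makes blow-ups jointly convex in $(x,t)$, and this excludes fronts at small scales.

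Section 2 contains the notation and a covering lemma. In Section 3 we estimate the speed of a solution in terms of its sections. In Section 4 we study second differences along lines, and in Section 5 we prove the results for measurable coefficients. Section 6 deals with the Harnack inequality and blow-ups, and Section 7 with $C^{2,\al}$ and $W^{2,q}$ regularity.

\section{Preliminaries}

Constants depending only on $n,p,\la,\La$ are called universal and are written $c,C$. Any further dependence is indicated. We write $z=(x,t)$ and $Q_r=B_r\times(-r^2,r^2)$.

\begin{defn}
A solution of \eqref{eq} is a continuous function $u$, convex in $x$ and nondecreasing in $t$, with the following property. If $\varphi\in C^2$, $D^2\varphi>0$, touches $u$ from above (below) at an interior point, then $\varphi_t\le\La(\det D^2\varphi)^p$ (respectively $\varphi_t\ge\la(\det D^2\varphi)^p$) there. When $b$ is assumed continuous, $\la$ and $\La$ are replaced by the value of $b$ at that point.
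\end{defn}

This is the usual notion \cite{CIL} for the operator $F$ given by $F(X)=(\det X)^p$ if $X\ge0$ and $F(X)=0$ otherwise. A function that is convex in $x$ and monotone in $t$ has, at almost every $z_0$, a parabolic Taylor expansion with error $o(|x-x_0|^2+|t-t_0|)$ \cite[Appendix 2]{Kr}. Its coefficients $u_t$ and $D^2u$ are the densities of the absolutely continuous parts of the distributional derivatives. For a solution they satisfy the two inequalities above almost everywhere.

Besides the strictness in \eqref{moving}, which is \cite[Corollary 5.4]{DS}, we quote the following result. It is needed only for Corollary \ref{cor}.

\begin{thm}[{\cite[Theorem 5.3]{DS}}]\label{DSthm}
Let $u$ be a solution in $\om\times[0,T]$. If the set where $u(\cdot,T)$ agrees with a supporting plane contains a segment and has an extremal point in $\om$, then $u(\cdot,0)=u(\cdot,T)$ on this set.
\end{thm}

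Let $u$ be strictly convex in $x$ on a closed ball $\bar B$, and put
$$v(\xi,t)=\max_{x\in\bar B}\{\xi\cdot x-u(x,t)\}.$$
The maximum point $X(\xi,t)=Dv(\xi,t)$ is continuous. Suppose that $\varphi$, with $D^2\varphi>0$, touches $v$ from above (below) at a point where $X\in B$. Then the local Legendre transform of $\varphi$ touches $u$ from below (above) at $(X,t)$, with Hessian $(D^2\varphi)^{-1}$ and time derivative $-\varphi_t$. So if $u$ is a solution and $b$ is continuous, then
\begin{equation}\label{dual}
-\varphi_t(\det D^2\varphi)^p\ge b(X,t)\qquad(\text{respectively }\le b(X,t)).
\end{equation}
This is the meaning of the equation in Corollary \ref{cor}. The same argument applies with the roles of $u$ and $v$ exchanged.

For a positive definite matrix $A$ and $h>0$, the rescaling
$$u_{z,A,h}(\zeta,s)=\frac1h\,u\big(x+\sqrt h\,A^{-1/2}\zeta,\ t+h(\det A)^{-p}s\big)$$
preserves \eqref{eq}, as does the subtraction of an affine function of $x$. It turns
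$$Q(z,A,h)=\{(x+\zeta,t'):\ A\zeta\cdot\zeta<h,\ |t'-t|<h(\det A)^{-p}\}$$
into $Q_1$. We let $\dist(A,A')$ be the least $d$ with $e^{-d}A\le A'\le e^dA$. Degenerate matrices are at infinite distance.

The next lemma replaces the engulfing property. Using one fixed geometry for each level is an idea of Kinnunen and Lewis \cite{KL}. Here the levels are matrices.

\begin{lem}\label{cover}
Let $E,G\subset\R^{n+1}$ with $G$ measurable. Suppose that each $z\in E$ has a cylinder $Q=Q(z,A,h)$, with $h$ bounded independently of $z$, such that
$$|Q\cap G\cap\{\dist(D^2u,A)\le N\}|\ge|Q|/N.$$
Then $E$ is covered by countably many of the cylinders $Q(z,A,C_0h)$, and the sum of their measures is at most $C(N)|G|$. Here $C_0$ is universal.
\end{lem}

\begin{proof}
Let $\{A_j\}$ be a maximal $1$-separated set of positive definite matrices. Split $E$ into sets $E_j$ on which $\dist(A,A_j)\le1$. For $z\in E_j$,
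$$Q(z,A_j,h/C)\subset Q(z,A,h)\subset Q(z,A_j,Ch).$$
For fixed $j$ the sets $Q(z,A_j,r^2)$ are the balls of a metric. Vitali's lemma gives a cover of $E_j$ of the required form, with total measure at most
$$CN\,|G\cap\{\dist(D^2u,A_j)\le N+1\}|.$$
The space of matrices is homogeneous and its closed balls are compact. Hence a ball of radius $N+1$ contains at most $C(N)$ of the $A_j$, and we can sum over $j$.
\end{proof}

\section{Estimates in time}

We begin with the integrability of $u_t$, for which we use the map from the Krylov--Tso maximum principle \cite{Ts}. For a compact set $E$ in the interior of the domain let
$$\Psi(E)=\{(\xi,\ \xi\cdot x-u(x,t)):\ (x,t)\in E,\ \xi\in\partial u(x,t)\},$$
where $\partial u$ is the subdifferential in $x$.

\begin{lem}\label{energy}
Let $u$ be a solution in $B_1\times(t_1,t_2)$. Then
\begin{equation}\label{area}
\int_Eu_t\det D^2u\le|\Psi(E)|.
\end{equation}
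The distribution $u_t$ is a function, and if $|u|\le M$ then
$$\int_{B_{1/2}\times(t_1,t_2)}u_t^{1+1/p}\le C(M).$$
\end{lem}

\begin{proof}
For a smooth function with $u_t>0$ and $D^2u>0$, the map $(Du,x\cdot Du-u)$ is injective, and the absolute value of its Jacobian is $u_t\det D^2u$. Mollifying, adding a small multiple of $|x|^2+t$, and using Fatou's lemma, we get \eqref{area} for the pointwise derivatives of any continuous function that is convex in $x$ and nondecreasing in $t$.

We apply this to $u^\delta(x,t)=\sup_s\{u(x,s)-(t-s)^2/\delta\}$, which is Lipschitz in $t$ and is a subsolution away from $t_1,t_2$. Almost everywhere there,
$$(u^\delta_t)^{1+1/p}\le\La^{1/p}u_t^\delta\det D^2u^\delta.$$
For $E\subset \bar B_{1/2}\times(t_1,t_2)$ the set $\Psi(E)$ lies in a ball of radius $C(M)$. We conclude by letting $\delta\to0$.
\end{proof}

In the rest of this section and in the next one we assume \eqref{H}. We extend $u$ to all $x\in\R^n$ as $\min_{x'\in\bar\om}\{u(x',t)+L|x-x'|\}$. The extension is convex and $L$-Lipschitz in $x$, nondecreasing in $t$, and at least $10n$ outside $\om$. Define the symmetric sections and their natural times by
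\begin{gather*}
M_h(x,t)=\{\zeta:\ u(x+\zeta,t)+u(x-\zeta,t)-2u(x,t)\le2h\},\\
\tau_h(x,t)=|M_h(x,t)|^{2p}\,h^{1-np}.
\end{gather*}
By convexity $M_{Rh}\subset RM_h$ for $R\ge1$, so $\tau_{Rh}\le C(R)\tau_h$. In the following three statements
$$u(x,t)\le2,\qquad0<h\le1,$$
and all times lie in $[0,T]$. Then $u(\cdot,t)\le6$ on $x+M_h$, so this set is contained in $\om$. The two bounds for $\sigma$ below are versions of \cite[Propositions 3.12 and 3.3]{DS}.

\begin{lem}\label{forward}
If $u(x,t+\sigma)\le u(x,t)+h$, then $\sigma\le C\tau_h(x,t)$.
\end{lem}

\begin{proof}
Among the affine functions $\ell$ with $\ell(x)=u(x,t)+2h$, choose one that minimizes $\int_\om(\ell-u(\cdot,t))^+$. Then $S=\om\cap\{u(\cdot,t)<\ell\}$ has center of mass $x$. Hence $x+\zeta\in S$ implies $x-\zeta/n\in S$. Since $\ell>0$ on $S$, it follows that at time $t$
$$\ell\le(n+1)\ell(x)<10n,\qquad u-\ell\ge-2(n+1)h\qquad\text{in }S.$$
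Thus $S\Subset\om$. Also $(S-x)/n\subset M_{2h}$. By John's lemma, $S-x$ lies in an ellipsoid $\{A\zeta\cdot\zeta<h\}$ of volume at most $C|M_h|$.

Define $\tau$ by $\la(\det A)^p\tau=2(n+1)h$, so that $\tau\le C\tau_h$. If $\sigma\ge\tau$, the comparison principle in $S\times[t,t+\tau]$ gives
$$u(x+\zeta,t+s)\ge\ell(x+\zeta)+\tfrac12(A\zeta\cdot\zeta-h)+\la(\det A)^p(s-\tau).$$
Then $u(x,t+\tau)\ge u(x,t)+\frac32h$, a contradiction.
\end{proof}

We call $(x,t,h)$ \emph{$K$-good}, where $K\ge1$, if $u(x,t-\sigma)=u(x,t)-h$ for some $\sigma\le K\tau_h(x,t)$.

\begin{lem}\label{backward}
a) If $u(x,t-\sigma)=u(x,t)-h$, then $\sigma\ge c\tau_h(x,t)$.

b) Let $(x,t,h)$ be $K$-good. There are $N=N(K)$, a matrix $A$ with $\{A\zeta\cdot\zeta<h\}\subset M_h(x,t)$, and a cylinder $Q=Q(z,A,CKh)$, such that
$$\dist(D^2u,A)\le N,\qquad u\le u(x,t)+2h$$
on a subset of $Q\cap(\om\times(0,T))$ of measure at least $|Q|/N$.
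\end{lem}

\begin{proof}
Let $\{A\zeta\cdot\zeta<h\}$ be the largest ellipsoid in $M_h$. Then $h(\det A)^{-p}$ is comparable to $\tau_h$. Let $\ell$ support $u(\cdot,t)$ at $x$, let $\tilde u=(u-\ell)_{z,A,h}$, and let $s=-s_0$ correspond to the time $t-\sigma$. We have $0\le\tilde u(\cdot,0)\le2$ in $B_1$ and $\tilde u(0,-s_0)=-1$. By convexity and monotonicity,
$$|\tilde u|\le4\ \text{ in }B_1\times[-s_0,0],\qquad\tilde u(\cdot,-s_0)\le-\tfrac12\ \text{ in }B_{1/6}.$$
Let $B^-$ be a half of $B_{1/6}$ corresponding to points where $\ell\le\ell(x)$, and let $E=B^-\times(-s_0,0)$. At the points corresponding to $E$ we have $u\le u(x,t)+2h$. By Lemma \ref{energy},
$$\int_E\tilde u_s\ge\tfrac12|B^-|,\qquad\int_E\tilde u_s^{1+1/p}\le C.$$
H\"older's inequality now gives $|E\cap\{\tilde u_s\ge1/(4s_0)\}|\ge c$. In particular $s_0\ge c$, which is a).

In b) we have $s_0\le CK$. Thus $\det D^2\tilde u\ge c(K)$ on a subset of $E$ of measure at least $c$. By convexity $\int_E\Delta\tilde u\le CK$, so $\Delta\tilde u\le CK$ on half of this subset. There $\dist(D^2\tilde u,I)\le C(K)$.
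\end{proof}

\begin{cor}\label{rate}
If $u(x,t)-u(x,t-\sigma)\le h\le H<u(x,t)-u(x,0)$ and $H\le1$, then $\sigma\le Ct\,(h/H)^{\gamma_0}$ with $\gamma_0>0$ universal.
\end{cor}

\begin{proof}
For $2^kh\le H$ let $\sigma_k\le t$ be the largest number with $u(x,t-\sigma_k)=u(x,t)-2^kh$. Lemmas \ref{forward} and \ref{backward} a), applied at $(x,t-\sigma_k)$ with height $2^kh$, give $\sigma_{k+1}-\sigma_k\ge c\sigma_k$. Since $\sigma\le\sigma_0$, the claim follows.
\end{proof}

\section{The geometry of second differences}

In this section we compare the set where second differences of $u$ are large with the set where its second derivatives are large. Fix a unit vector $e$, let $I_r(x)=\{x+se:|s|<r\}$, and put
$$\Theta(x,t,r)=\tfrac12\big(u(x+re,t)+u(x-re,t)\big)-u(x,t).$$
We write $\mu$ for the distributional second derivative in the direction $e$, either on a line at a fixed time or in space-time. We write $u_{ee}$ for the density of its absolutely continuous part. Since $\Theta=\frac12\int(r-|s|)^+d\mu(x+se)$, the quotient $\Theta/r$ is nondecreasing in $r$, and
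\begin{gather}
\Theta(x,t,r)\le\tfrac r2\,\mu(I_r(x))\le\Theta(x,t,2r),\label{mass}\\
\Theta(x+se,t,r+|s|)\ge\Theta(x,t,r).\label{shift}
\end{gather}
For large $a$ we define the following subsets of $\om\times(0,T)$:
\begin{align*}
U_a&=\{u<1+a^{-1/2}\},\qquad W_a=U_a\cap\{u_{ee}>a\},\\
O_a&=U_a\cap\{\Theta(x,t,r)>ar^2\text{ for some }r>0\},\\
Z_a&=O_a\cap\{u(x,t)-u(x,0)\le\tfrac12ar^2\le\Theta(x,0,r)\text{ for some }r>0\}.
\end{align*}
The set $Z_a$ accounts for second differences inherited from the initial data.

\begin{prop}\label{main}
For $0<\eta<1$ and $a\ge a_0(\eta,L)$,
$$|O_a|\le|Z_a|+C\eta\,|O_{a/200}|+C(\eta)\,|W_{c(\eta)a}|.$$
\end{prop}

Note that $\Theta\ge ar^2$ forces $r\le L/a$ and $ar^2\le L^2/a$. For this reason, each time we pass from one point to another below, the value of $u$ increases by at most $CL^2/a$. For large $a$ such a step leads from $U_a$ into $U_{a/2}$. We use this without further mention.

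When time runs backward, a large second difference at $x$ may disappear although $u(x,\cdot)$ stays constant. We first reduce to points where this does not happen.

\begin{defn}
A point $(x,t)\in U_a$ is \emph{stable with height} $k=a\rho^2>0$ if $u(x,0)<u(x,t)-k$ and
$$\Theta(x,t',\rho)>k\quad\text{for all }t'\in[0,T]\text{ with }|u(x,t')-u(x,t)|\le k.$$
We denote by $P_a$ the set of points that are stable with some height.
\end{defn}

Stability is an open condition on $(x,t,k)$.

\begin{lem}\label{stable}
For $a\ge a_0(L)$ we have
$$\mu(O_a)\le20a\,|O_{a/5}|,\qquad|O_a\setminus Z_a|\le C|P_{a/20}|.$$
\end{lem}

\begin{proof}
It suffices to argue at a fixed time $t$, on a line parallel to $e$. For $(x,t)\in O_a$ let $r$ be the largest radius with $\Theta(x,t,r)\ge ar^2$, and put $h=ar^2$. By \eqref{mass}, $\mu(I_{5r}(x))\le40ar$. By \eqref{shift}, $\Theta(x',t,2r)\ge h$ for $x'\in I_r(x)$, so $I_r(x)\times\{t\}\subset O_{a/5}$. Vitali's lemma gives the first inequality.

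Suppose in addition that $(x,t)\notin Z_a$. For $t'\le t$ let $g(t')$ be the maximum of $u(\cdot,t)-u(\cdot,t')$ on $\bar I_r(x)$. Then $\Theta(x,t',r)\ge h-g(t')$. Hence $g(0)>h/2$, and $g(t_*)=h/2$ for some $t_*\in(0,t)$.

After subtracting a supporting line we have $0\le u(\cdot,t)\le8h$ and $u(\cdot,t_*)\le8h$ on $I_{2r}(x)$, while $u(\cdot,t_*)\ge-h/2$ on $I_r(x)$. Both functions are therefore $9h/r$-Lipschitz on $I_r(x)$. So there is an interval $I'\subset I_r(x)$ of length $cr$ on which $u(\cdot,t)-u(\cdot,t_*)\ge h/4$.

We claim that $(x',t)\in P_{a/20}$ for $x'\in I'$, with $\rho=2r$ and $k=h/5$. Clearly $u(x',0)<u(x',t)-k$. Let $|u(x',t')-u(x',t)|\le k$, which forces $t'>t_*$. If $t'\le t$, then
$$\Theta(x',t',2r)\ge\Theta(x,t',r)\ge h/2>k.$$
If $t'\ge t$, monotonicity in time gives
$$\Theta(x',t',2r)\ge\Theta(x',t,2r)-k\ge h-k>k.$$
This proves the claim, and Vitali's lemma gives the second inequality.
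\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By Lemma \ref{stable} it is enough to show that
\begin{equation}\label{Pa}
|P_a|\le C\eta\,|O_{a/10}|+C(\eta)\,|W_{c(\eta)a}|.
\end{equation}

\emph{Step 1: choice of the height.} For $x\in\om$ and $y\in\R$ let
$$d_x(y)=\sup\,\big(k-|y-u(x,t)|\big)^+,$$
where the supremum is over all $t,k$ such that $(x,t)\in P_a$ is stable with height $k$. We set $d_x=0$ if there are none. This function is lower semicontinuous in $(x,y)$, so the sets below are measurable. It is $1$-Lipschitz and compactly supported in $y$, is at most $L^2/a$, and vanishes for $y\le u(x,0)$. To a point $(x,t)$ we attach the numbers
$$d=d_x(u(x,t)),\qquad R=\sqrt{d/a}.$$
If $(x,t)$ is stable with height $a\rho^2$, then $\rho\le R$. At any point where $d>0$, the definitions provide $\rho'\ge R/2$ with $\Theta(x,t,\rho')>a\rho'^2$. By \eqref{shift}, with radius $3\rho'$,
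\begin{equation}\label{inside}
I_R(x)\times\{t\}\subset O_{a/10}\qquad\text{whenever }d>0.
\end{equation}

\emph{Step 2: most points are good.} Fix $x$. Divide each component of $\{d_x>0\}$ by an increasing sequence $y_i$, $i\in\mathbb Z$, with
$$\int_{y_i}^{y_{i+1}}\frac{dy}{d_x(y)}=1.$$
This is possible because the integral diverges at both ends of the component. The intervals
$$J_i=\{t\in[0,T]:\ y_i\le u(x,t)<y_{i+1}\}$$
are disjoint. By \eqref{inside} their total length, over all components, is at most $|\{t:(x,t)\in O_{a/10}\}|$.

Call $t\in J_i$ exceptional if $|J_i|<\eta|J_{i-1}|$ or if $t+\eta|J_i|\notin J_i$. The exceptional times have measure at most $2\eta\sum|J_i|$.

Let $t\in J_i$ be nonexceptional. On $[y_{i-1},y_{i+1}]$ the oscillation of $\log d_x$ is at most $2$. Hence $y_i-y_{i-1}$ and $y_{i+1}-y_i$ lie between $d/8$ and $8d$. Lemma \ref{forward} gives
$$\eta|J_i|\le C\tau_{8d}(x,t)\le C\tau_{d/8}(x,t).$$
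Since $u(x,0)<y_{i-1}$, we also have $u(x,t-\sigma)=u(x,t)-d/8$ for some
$$\sigma\le|J_{i-1}|+|J_i|\le2|J_i|/\eta.$$
Thus $(x,t,d/8)$ is $K$-good with $K=C\eta^{-2}$. Let $P'$ be the set of points of $P_a$ at which this conclusion fails. By Fubini's theorem,
$$|P'|\le2\eta\,|O_{a/10}|.$$

\emph{Step 3: at most points the second difference at scale $R$ is large.} Let $P''$ be the set of points of $P_a$ where $\Theta(x,t,10R)<\eta d$. Fix a time and a line parallel to $e$. On this line choose points $x_j$ of $P''$ such that the intervals $I_{R_j}(x_j)$ are disjoint and $V=\bigcup I_{5R_j}(x_j)$ contains $I_R(x)$ for every point $x$ of $P''$ on the line. By \eqref{mass},
$$\mu(V)\le\eta a\sum R_j.$$
Every such $x$ has a radius $\rho\le R$ with $\mu(I_\rho(x))>2a\rho$, and $I_\rho(x)\subset V$. By the weak type $(1,1)$ inequality these points have total length at most $C\mu(V)/a\le C\eta\sum R_j$. Using \eqref{inside} and integrating over lines and times, we find
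$$|P''|\le C\eta\,|O_{a/10}|.$$

\emph{Step 4: the remaining points.} Let $(x,t)\in P_a\setminus(P'\cup P'')$, and let $A$ be given by Lemma \ref{backward} b) with $h=d/8$. Since $\Theta(x,t,10R/\eta)\ge d>h$, the vector $(10R/\eta)e$ is not in $M_h$. Therefore
$$Ae\cdot e\ge\frac{\eta^2h}{100R^2}=\frac{\eta^2a}{800}.$$
It follows that the subset provided by Lemma \ref{backward} b) lies in $W_{c(\eta)a}$. Lemma \ref{cover} gives $|P_a\setminus(P'\cup P'')|\le C(\eta)|W_{c(\eta)a}|$, and \eqref{Pa} is proved.
\end{proof}

\section{$W^{2,1+\eps}$ regularity}

The results for measurable coefficients all come from the next estimate. Its proof is the usual argument for Gehring's lemma.

\begin{prop}\label{gehring}
Assume \eqref{H}. There are a universal $\eps_0>0$ and $a_0=a_0(L)$ with the following property. If $0<\eps\le\eps_0$ and
$$\mathcal Z:=\int_{a_0}^\infty a^\eps|Z_a|\,da<\infty,$$
then $\mu$ is absolutely continuous in $\{u<1\}$ and
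$$\int_{\{u<1\}}u_{ee}^{1+\eps}\le C(L)+C\mathcal Z.$$
\end{prop}

\begin{proof}
Take $\eps_0\le1$, and fix $\eta$ so that $200^2C\eta\le1/2$ in Proposition \ref{main}. Let
$$w=\min\{u_{ee},\,((u-1)^+)^{-2}\},\qquad w_N=\min\{w,N\}.$$
Then $W_a=\{w>a\}$ and $\int w\le C(L)$. Multiply the inequality of Proposition \ref{main} by $a^\eps$, integrate, and absorb the term containing $\eta$. The result is
\begin{equation}\label{int}
\int_{a_0}^Na^\eps|O_a|\,da\le C(L)+2\mathcal Z+C\int w_N^{1+\eps}.
\end{equation}
Up to a null set $W_a\subset O_{a/2}$, so Lemma \ref{stable} gives $\int_{W_a}w\le10a|O_{a/10}|$. We multiply this by $\eps a^{\eps-1}$ and integrate over $(10a_0,N)$. Together with \eqref{int} this yields
$$\int w\,w_N^\eps\le C(L)+C\mathcal Z+C\eps\int w_N^{1+\eps}.$$
If $C\eps_0\le1/2$, the last term can be absorbed. Letting $N\to\infty$ we obtain the bound.

Now \eqref{int} shows that $\liminf_{a\to\infty}a|O_a|=0$, so $\mu(\bigcap_aO_a)=0$ by Lemma \ref{stable}. On each line, $\mu(I_r(x))/r\to\infty$ as $r\to0$ almost everywhere with respect to the singular part of $\mu$. By \eqref{mass}, the singular part in $\{u<1\}$ is carried by $\bigcap_aO_a$. Hence it vanishes.
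\end{proof}

From now on $\eps=\min\{\eps_0,p/2,\gamma_0/2\}$. Each line has $\mu$-measure at most $2L$, so the weak type inequality gives
\begin{equation}\label{weak}
|\{x:(x,t)\in O_a\}|\le C(L)/a\qquad\text{for every }t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $(x,t)\in Z_a$ with radius $r$, and put $h=ar^2/2$. For large $a$ we have $h\le1$.

a) Since $\Theta(x,0,r)\ge h$, the chords of the symmetric convex set $M_h(x,0)$ in the direction $e$ have length at most $2r$. Thus $|M_h(x,0)|\le C(L)r$. Lemma \ref{forward} at $(x,0)$ gives
$$t\le C(L)\,r^{2p}h^{1-np}\le C(L)\,a^{-p}h^{1-(n-1)p}\le C(L)\,a^{-p}.$$
By \eqref{weak}, $|Z_a|\le C(L)a^{-1-p}$, so $\mathcal Z\le C(L)$. We apply Proposition \ref{gehring} in the coordinate directions and use that the matrix of measures $D^2u$ is nonnegative.

b) By \eqref{mass}, the maximal function of $u_{ee}(\cdot,0)\chi_\om$ in the direction $e$ is at least $a/2$ at $x$. The maximal theorem gives $\mathcal Z\le CT\int_\om u_{ee}(\cdot,0)^{1+\eps}$.
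\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} a)]
The statement on $u_t$ is contained in Lemma \ref{energy}. Fix $z_0=(x_0,t_0)$, a small ball $B$ around $x_0$, and a supporting plane $\ell$ at $z_0$. By strict convexity $u(\cdot,t_0)-\ell\ge\kappa>0$ on $\partial B$. On a short time interval around $t_0$, the function
\begin{equation}\label{norm}
\frac{10n}\kappa\,(u-\ell)+\frac12
\end{equation}
is nonnegative in $B$ and at least $10n$ on $\partial B$. After an affine change of time we may therefore assume \eqref{H}, with $0<t_0<T$ and $u(z_0)=1/2$.

Let $t_1=t_0/2$. By strict monotonicity, $u(\cdot,t_1)-u(\cdot,0)>H$ on $\bar B$ for some $H\in(0,1)$. Form the sets $Z_a$ with $t_1$ as the initial time. If $(x,t)\in Z_a$, then $u(x,t)-u(x,t_1)\le2L^2/a$. Corollary \ref{rate}, applied on $[0,T]$, gives $t-t_1\le C(L,H)a^{-\gamma_0}$. By \eqref{weak} we have $\mathcal Z<\infty$ for every $e$, and Proposition \ref{gehring} applies.
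\end{proof}

\begin{prop}\label{example}
If $(n-1)p>1$, there is a weak solution of the Gauss curvature flow with exponent $p$ with a local graph $u$ that satisfies \eqref{H} and whose Hessian, as a measure in space-time, has a singular part in $\{u<1\}$.
\end{prop}

\begin{proof}
Choose $k\in(1,2)$ and $m\ge3$ with $p\,(nk-2-2(n-1)/m)\ge k$. Let $f\in C^{1,k-1}(\R)$ be convex, with $f(0)=f'(0)=0$ and with $f''$ a Cantor measure whose support contains $0$. Take a closed convex hypersurface that contains the graph of
$$u_0=f(x_n)+10n\,((|x|-1)^+)^2$$
over $B_3$, and let it evolve as in \cite{A2}. For a short time its lower graph $u$ over $B_2$ solves an equation of the form \eqref{eq} and satisfies \eqref{H}.

Move the origin to any point of $B_{1/4}$ and subtract the tangent plane of $u_0$ there. Then $u_0\le C|x_n|^k$ in $B_{1/2}$. For small $\delta>0$ and $x=(x',x_n)\in B_{1/2}$ put
$$g=\big((|x'|-\tfrac14)^+\big)^m,\qquad\rho=(x_n^2+g^2+\delta^2)^{1/2}.$$
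The function $\rho^k$ is convex. Since $|Dg|^2+g|D^2g|\le Cg^{2-2/m}$, we have
$$D^2\rho^k\le C\rho^{k-2}\operatorname{diag}(\rho^{2-2/m},\dots,\rho^{2-2/m},1),$$
and so $(\det D^2\rho^k)^p\le C\rho^k$. The constants do not depend on $\delta$ or on the chosen point. Take $N$ large and then $N'$ large. For $t\le N/N'$ the function $(N+N't)\rho^k$ is a supersolution that lies above $u$ on the parabolic boundary. Letting $\delta\to0$, we see that the chosen point does not move. In the original coordinates, $u=f(x_n)$ in $B_{1/4}\times[0,N/N']$.
\end{proof}

\section{The geometry of blow-ups}

In the last two sections $u$ is as in Theorem \ref{thm1} and $b$ is continuous. We say that $u$ is \emph{$\delta$-flat at $(z,A,h)$} if, for some affine function $\ell(\zeta)$,
$$\big|u_{z,A,h}-\ell-\tfrac12|\zeta|^2-b(z)s\big|\le\delta\qquad\text{in }Q_2.$$
The purpose of this section is to find one flat scale at every point.

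\begin{thm}\label{flat}
For every $z_0$ and $\delta>0$ there is a cylinder $Q(z_0,A,h)$, of diameter as small as we wish, such that $u$ is $\delta$-flat at $(z_0,A,h)$.
\end{thm}

For ancient solutions of the Gauss curvature flow, the Harnack inequality of \cite{Ch} says that the space-time track is convex. The next proposition is a local, approximate version of this. It is proved by a concavity maximum principle in the spirit of Korevaar \cite{Ko}. Multi-point maximum principles are used for global Harnack inequalities for other equations in \cite{AHS}.

\begin{prop}\label{harnack}
Given $z_0$ and $m>1$, the inequality
\begin{equation}\label{three}
2u(x,t)\le u(x+\zeta,t+m\sigma)+u(x-\zeta,t-\sigma)
\end{equation}
holds whenever $|(x,t)-z_0|$, $|\zeta|$ and $\sigma\ge0$ are sufficiently small.
\end{prop}

\begin{proof}
Choose $\kappa>0$ with
\begin{equation}\label{kappa}
2(1+\kappa)^{2+np}<m^{1/2}+m^{-1/2}.
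\end{equation}
Take $z_0=0$, and take $r$ so small that $b_-\le b\le b_+=(1+\kappa)b_-$ in $\bar Q_{4r}$ for some constant $b_-$. Let $v$ be the Legendre transform of $u$ over $\bar B_{4r}$, with maximum point $X$. Fix $(x_1,t_1)\in Q_r$ and set
$$g(\xi,t)=v(\xi,t)-\xi\cdot x_1+u(x_1,t_1).$$
Since $\xi$ is a subgradient at $X$,
$$g\ge\big[u(x_1,t_1)-u(x_1,t)\big]+\big[u(x_1,t)+u(X,t)-2u(\tfrac{x_1+X}2,t)\big].$$
Both brackets are nonnegative for $t\le t_1$. By strict monotonicity and strict convexity there is $\theta>0$ such that $(X,t)\in Q_{2r}$ on
$$\Gamma=\{(\xi,t):\ t\le t_1,\ g\le\theta\}.$$
In particular $\Gamma$ is compact. Choose $\sigma_0$ so that for $(\xi,t)\in\Gamma$ and $|t'-t|\le m\sigma_0$,
$$(X(\xi,t'),t')\in Q_{3r},\qquad|v(\xi,t')-v(\xi,t)|\le\kappa\theta.$$
Both $\theta$ and $\sigma_0$ can be taken independent of $(x_1,t_1)$. We claim that
$$\Phi=v(\xi,t+m\sigma)+v(\xi,t-\sigma)-2v(\xi,t)-\kappa g(\xi,t)\le0\quad\text{on }\Gamma\times[0,\sigma_0].$$

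Since $v$ decreases in $t$, this holds where $g=\theta$ and where $\sigma=0$. If the claim fails, then for small $\delta>0$ the function
$$\Phi-\frac\delta{t_1-t}-\frac\delta{\sigma_0-\sigma}$$
has a positive maximum, attained only in the interior.

Suppose first that $v$ is smooth. Let $s_+,s_-,s_0$ and $Y_+,Y_-,Y_0$ be the values of $-v_t$ and $D^2v$ at the times $t+m\sigma$, $t-\sigma$, $t$ given by a maximum point. The conditions in $\sigma$, $t$ and $\xi$ read
\begin{equation}\label{jets}
ms_+\le s_-,\qquad s_++s_-\le(2+\kappa)s_0,\qquad Y_++Y_-\le(2+\kappa)Y_0.
\end{equation}
By \eqref{dual},
\begin{equation}\label{jets2}
Y_\pm>0,\qquad s_\pm(\det Y_\pm)^p\ge b_-,\qquad s_0(\det Y_0)^p\le b_+.
\end{equation}
The concavity of $\log\det$ gives $\det Y_0\ge(1+\kappa)^{-n}(\det Y_+\det Y_-)^{1/2}$. Hence $s_0\le(1+\kappa)^{1+np}\sqrt{s_+s_-}$, and
$$m^{1/2}+m^{-1/2}\le\frac{s_++s_-}{\sqrt{s_+s_-}}\le2(1+\kappa)^{2+np}.$$
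This contradicts \eqref{kappa}.

In general, replace $v$ in the first two terms of $\Phi$ by its sup-convolution in $t$, which is convex in $\xi$ and semiconvex in $(\xi,t)$. In the other terms replace $v$ by its inf-convolution in $(\xi,t)$. These functions inherit the first and the second inequality in \eqref{dual}, with $b_-$ and $b_+$ respectively. For a small fixed convolution parameter, the new function is locally semiconvex and still has an interior maximum.

By the theorems of Alexandrov and Jensen \cite[Appendix]{CIL}, a maximum point is the limit of points at which all three terms are twice differentiable and \eqref{jets} holds up to errors tending to zero. At these points $s_\pm,s_0$ are bounded, $Y_\pm\ge0$, and $Y_0$ is bounded above. So all six quantities are bounded. The inequality for $b_-$ keeps $Y_\pm$, and hence $Y_0$, uniformly positive definite. A subsequential limit therefore satisfies \eqref{jets} and \eqref{jets2}, and the claim follows as before.

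Finally take $\xi\in\partial u(x_1,t_1)$, so that $g(\xi,t_1)=0$. Then
$$v(\xi,t_1+m\sigma)+v(\xi,t_1-\sigma)\le2\xi\cdot x_1-2u(x_1,t_1).$$
Using $x_1+\zeta$ and $x_1-\zeta$ in the definition of $v$, we obtain \eqref{three}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
By the normalization \eqref{norm}, Lemmas \ref{forward} and \ref{backward} a) hold near $z_0$ for small heights. We may assume that $z_0=0$, $b(0)=1$, $u(0,0)=0$ and $u(\cdot,0)\ge0$. Write $y(t)=u(0,t)$.

\emph{Step 1: there are $\sigma_j\to0$ such that}
\begin{equation}\label{linear}
y(t\sigma_j)/y(\sigma_j)\to t\qquad\text{for all }t\ge0.
\end{equation}
For $m>1$ and small $s>0$, inequality \eqref{three} gives
$$|y(-s-s/m)|\le2|y(-s)|,\qquad0<|y(-s)|\le y(ms).$$
We iterate the first inequality with $m$ close to $1$. It follows that for each $\gamma>1$ we have $y(s)\ge s^\gamma$ for all small $s$. Consequently, for each $R>1$ there are $s_i\to0$ with $\limsup y(R^2s_i)/y(s_i)\le R^2$.

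A subsequence of $y(ts_i)/y(s_i)$ converges pointwise on $[0,R^2]$ to a nondecreasing function $\bar y\le R^2$, with $\bar y(0)=0$ and $\bar y(1)=1$. By \eqref{three},
$$2\bar y(t)\le\bar y(t_-)+\bar y(t_+)\qquad\text{if }t_-<t<\tfrac12(t_-+t_+).$$
This excludes jumps, and so $\bar y$ is continuous and convex on $[0,R^2)$. Thus $\bar y(t)\le t$ there, with equality at $t=1$ and hence everywhere. We take the scales $Rs_i$, let $R\to\infty$, and select a diagonal sequence.

\emph{Step 2: the blow-up.} Let $h_j=y(\sigma_j)$. By \eqref{linear} and Lemmas \ref{forward} and \ref{backward} a), $\tau_{h_j}(0,2\sigma_j)$ is comparable to $\sigma_j$. So there are matrices $A_j$ with
$$h_j(\det A_j)^{-p}=\sigma_j,\qquad\{A_j\zeta\cdot\zeta<c^2h_j\}\subset M_{h_j}(0,2\sigma_j).$$
The functions $u_j=u_{0,A_j,h_j}$ satisfy $0\le u_j\le7$ in $B_c\times[0,2]$. By strict convexity the sets $M_{h_j}(0,2\sigma_j)$ shrink to a point. Hence compact sets in the new variables correspond to sets that shrink to $z_0$.

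Along a subsequence, the space-time epigraphs of the $u_j$ converge in the sense of Kuratowski to the epigraph of a lower semicontinuous function $\bar u$ on $\R^{n+1}$, possibly with infinite values. Proposition \ref{harnack}, with $m\downarrow1$, shows that this closed set is midpoint convex. So $\bar u$ is convex in $(x,t)$. It is nondecreasing in $t$, and it never equals $-\infty$ because it is finite in $B_c\times(0,2)$. By \eqref{linear} its epigraph contains the ray $\{(0,t,t):t\ge0\}$. Therefore
\begin{equation}\label{speed}
\bar u(x,t)\le\bar u(x,t+s)\le\bar u(x,t)+s\qquad\text{for }s\ge0.
\end{equation}
In particular, the interior of $\{\bar u<\infty\}$ is a cylinder $D\times\R$, with $D\supset B_c$ convex.

In $D\times\R$ the convergence $u_j\to\bar u$ is locally uniform. The lower bound is part of the convergence of the epigraphs. For the upper bound near $(x,t)$, approximate $\bar u$ at the vertices of a small simplex around $x$ at a slightly later time, and use the convexity and monotonicity of $u_j$. Thus $\bar u_t=(\det D^2\bar u)^p$ in $D\times\R$, and $\bar u(0,t)=t$ for $t\ge0$.

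A supporting plane of $\bar u$ at $(0,1)$ has the form $t+q\cdot x$. Subtracting $q\cdot x$ from all the functions, we may assume $\bar u\ge t$.

\emph{Step 3: the limit for large times.} By \eqref{speed}, as $t\to\infty$ the functions $\bar u(\cdot,t)-t$ decrease to a convex function $w\ge0$ with $w(0)=0$. The function $w+t$ is a locally uniform limit of solutions, so $\det D^2w=1$ in $D$. Comparison with paraboloids bounds the volume of the ellipsoids contained in $S_k=D\cap\{w<k\}$. Hence these open convex sets are bounded.

We show that $\bar S_1\subset S_4$. Let $x\in S_1$, and fix $t$ with $\bar u(x,t)<t+1$. By \eqref{speed}, $u_j(x,t+\frac12)\le u_j(x,t)+1$ for large $j$. By Lemma \ref{forward}, the symmetric section $M^j$ of $u_j$ at $(x,t)$ with height $1$ has $|M^j|\ge c$. Any limit $\zeta$ of points of the sets $M^j$ satisfies
$$\bar u(x+\zeta,t)+\bar u(x-\zeta,t)<2t+4,$$
and so $x\pm\zeta\in\bar S_4$. The sets $M^j$ are convex and contain $0$, so they are uniformly bounded for large $j$. It follows that
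$$|(S_4-x)\cap(x-S_4)|\ge c.$$
The left side tends to zero as $x$ approaches $\partial S_4$. This proves $\bar S_1\subset S_4\subset D$.

Thus $w=1$ on $\partial S_1$. By the classical theory of the equation $\det D^2w=1$ with constant boundary data (see \cite{F}), $w$ is smooth in $S_1$ and $D^2w>0$.

\emph{Step 4: conclusion.} We have $\bar u\ge w+t$, with equality at $(0,1)$. The equation is smooth and uniformly parabolic near the smooth solution $w+t$. The barrier proof of the strong maximum principle tests $\bar u$ only with small smooth perturbations of $w+t$, so it applies here. It gives $\bar u=w+t$ in $S_1\times(-\infty,1]$. Hence $\bar u$ is $\delta/2$-flat at $(0,D^2w(0),h)$ for some small $h$. For large $j$, the function $u_j$ is $\delta$-flat there.
\end{proof}

\section{$C^{2,\al}$ and $W^{2,q}$ regularity}

Starting from a flat scale, we can use Caffarelli's perturbation method \cite{C}. We need Y. Wang's parabolic version \cite[Corollary 1.2]{Wy} of Savin's small perturbation theorem \cite{S}. In our setting it reads as follows.

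\emph{Let $b_0\in[\la,\La]$ and $P=\frac12|x|^2+b_0t$. Let $w$ be a viscosity solution of $w_t=b_0F(D^2w)$ with $|w-P|\le\delta$ in $Q_1$. If $\delta$ is smaller than a universal constant, then in $Q_{1/4}$ the function $w$ has a universal parabolic $C^{2,1/2}$ bound, and $|D^2w-I|\le1/2$.}

Linear Schauder theory then bounds the higher derivatives of $w$. Applied to the linear equation satisfied by $w-P$, it gives
\begin{equation}\label{wang}
\|w-P\|_{C^3(Q_{1/8})}\le C\delta.
\end{equation}

\begin{lem}\label{improve}
Given $\gamma\in(0,1)$, there are $\rho,\delta_0,C_1>0$, depending on $\gamma$ and the universal constants, with the following property. Suppose that $u$ is $\delta$-flat at $(z,A,h)$, that $|b-b(z)|\le\omega$ in $Q(z,A,4h)$, and that $\delta,\omega\le\delta_0$. Then $u$ is $(\rho^\gamma\delta+C_1\omega)$-flat at $(z,A',\rho^2h)$ for some $A'$ with
$$\dist(A,A')\le C_1\delta\le\log2,\qquad Q(z,A',4\rho^2h)\subset Q(z,A,h).$$
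\end{lem}

\begin{proof}
Rescale so that $|u-P|\le\delta$ in $Q_2$, with $b_0=b(z)$. Let $w$ solve $w_t=b_0F(D^2w)$ in $Q_1$, with $w=u$ on the parabolic boundary. The comparison principle holds by \cite[Theorem 8.2]{CIL}, and $w$ exists by Perron's method. At a lateral boundary point $(x_0,t_0)$ we can use the barriers
\begin{gather*}
u(x_0,t_0)+\eta+N(t-t_0)^++N(1-x\cdot x_0),\\
u(x_0,t_0)-\eta-N(t_0-t)^+-N(1-x\cdot x_0)-N'(1-|x|^2),
\end{gather*}
with $\eta$ small and $N$, $N'$ large. At the initial time we use supporting planes and steep paraboloids.

By comparison $|w-P|\le\delta$, so \eqref{wang} holds. The functions $u((1+C\omega)x,t)$ and $u((1-C\omega)x,t)$ are a subsolution and a supersolution of the equation for $w$. Since $u$ is Lipschitz in $x$, they differ from $u$ by at most $C\omega$. Hence $|u-w|\le C\omega$ in $Q_1$.

The second order parabolic Taylor polynomial $P'$ of $w$ at the origin solves the same equation as $w$. It satisfies
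$$|D^2P'-I|\le C\delta,\qquad|u-P'|\le C\delta\rho^3+C\omega\quad\text{in }Q_{4\rho}.$$
We take $A'=D^2P'$, choose $\rho\le1/32$ with $C\rho\le\rho^\gamma$, and then choose $\delta_0$ small.
\end{proof}

\begin{lem}\label{measure}
For each $\eta>0$ there is $\delta>0$ with the following property. If $u$ is $\delta$-flat at $(z,A,h)$ and $|b-b(z)|\le\delta$ in $Q(z,A,4h)$, then
$$|Q(z,A,h)\cap\{\dist(D^2u,A)\ge\log2\}|\le\eta\,|Q(z,A,h)|.$$
\end{lem}

\begin{proof}
Let $u_j\to P$ and $b_j\to b_0$ uniformly in $Q_2$. We must show that $D^2u_j\to I$ in measure in $Q_1$. Put $g_j=\partial_tu_j/b_0$. By Lemma \ref{energy}, and in particular by \eqref{area},
$$\int_{Q_1}g_j\to|Q_1|,\qquad\limsup\int_{Q_1}g_j^{1+1/p}\le|Q_1|.$$
The strict convexity of $s^{1+1/p}$ gives $g_j\to1$ in measure, and so $\det D^2u_j\to1$ in measure. Also $\limsup\int_{Q_1}\Delta u_j\le n|Q_1|$. By Fatou's lemma, the nonnegative functions $\Delta u_j-n(\det D^2u_j)^{1/n}$ tend to zero in $L^1$. The claim follows from the equality case of the arithmetic-geometric mean inequality.
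\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} b) and c)]
Fix $z_0$ and $\gamma\in(0,1)$, with $\gamma>\al$ in case c). By Theorem \ref{flat} and continuity, there are $A_0,h_0$ such that $u$ is $\delta_0$-flat at $(z,A_0,h_0)$ for all $z$ with $|z-z_0|<2r$, for some $r>0$. We may also assume that the oscillation of $b$ on these cylinders is as small as we like.

We iterate Lemma \ref{improve}. This gives matrices $A_k(z)$ such that $u$ is $\delta_k$-flat at $(z,A_k,h_k)$, where
$$h_k=\rho^{2k}h_0,\qquad\delta_{k+1}=\rho^\gamma\delta_k+C_1\omega_k\le\delta_0.$$
Here $\omega_k$ is the supremum over $z$ of the oscillation of $b$ in $Q(z,A_k,4h_k)$. The diameters of these cylinders are $O(2^{-k})$, uniformly in $z$. Hence $\omega_k\to0$ and $\delta_k\to0$.

c) If $b$ is H\"older continuous, then $\omega_k$ and $\delta_k$ decay geometrically. So $\dist(A_k,A_0)$ is bounded, and the cylinders are comparable to standard parabolic cylinders of radius $\rho^k$. This improves the bounds to $\omega_k=O(\rho^{k\al})$ and $\delta_k=O(\rho^{k\al})$. Thus, uniformly in $z$, the function $u$ is within $O(\rho^{k(2+\al)})$ of a parabolic quadratic polynomial on the cylinder of radius $\rho^k$ around $z$. This characterizes $C^{2+\al,1+\al/2}$. Moreover $D^2u(z)=\lim A_k(z)>0$.

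b) Put $\nu(A)=\max\{|A|,|A^{-1}|\}$, with the operator norm and with $\nu=\infty$ for degenerate $A$. For large $a$ let
$$E_a=\{z:\ |z-z_0|<r+a^{-1/2},\ \nu(D^2u(z))>a\},$$
where we keep only points at which $u$ has a second order expansion. At such a point, comparing second differences shows that $A_k(z)\to D^2u(z)$.

For $z\in E_{4a}$ let $k$ be the first index with $\nu(A_k)\ge a$. Since $\nu(A_{k+1})\le2\nu(A_k)$, we have $\nu(A_k)<2a$ and $2^k\ge a/\nu(A_0)$. So $Q(z,A_k,h_k)$ has diameter $O(1/a)$. Given a small $\eta$, Lemma \ref{measure} applies to this cylinder once $a$ is large. It shows that the cylinder lies in $E_{a/2}\setminus E_{4a}$, except for a fraction $\eta$ of its measure. Lemma \ref{cover}, applied to the cylinders $Q(z,A_k,h_k/C_0)$ with $G=E_{a/2}$ and $N=2$, gives
$$|E_{4a}|\le C\eta\,|E_{a/2}|\qquad\text{for all large }a.$$
Since $\eta$ is arbitrary, $|E_a|$ decays faster than any power of $a$. Hence $\nu(D^2u)\in L^q$ near $z_0$ for every $q<\infty$. By part a) the derivatives have no singular part, and the statements on $u_t$ follow from the equation.
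\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $(\xi_0,t_0)$ and let $u$ be the Legendre transform of $v$ over a small ball around $\xi_0$. Then $Du$ is continuous. In a cylinder around the compact convex set $\partial v(\xi_0,t_0)\times\{t_0\}$, the function $u$ is strictly increasing in $t$ and solves \eqref{eq} with $b=f(Du,t)$.

The set $\partial v(\xi_0,t_0)$ is where $u(\cdot,t_0)$ agrees with its supporting plane of slope $\xi_0$. By Theorem \ref{DSthm} it is a single point. Since $(\xi_0,t_0)$ is arbitrary, $v$ is $C^1$ in $\xi$. So $u$ is strictly convex near that point, and Theorem \ref{thm1} b) applies.

Let $u_\delta$ be mollifications of $u$, and let $v_\delta\to v$ be their local Legendre transforms. Matrix inversion is convex, so $(D^2u_\delta)^{-1}$ is bounded in every $L^q_{loc}$, as are $D^2u_\delta$ and $\partial_tu_\delta$. The change of variables $\xi=Du_\delta$ then bounds $D^2v_\delta$ and $\partial_tv_\delta$ in every $L^q_{loc}$. This proves the first assertion.

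By the Sobolev embedding $Du$ is H\"older continuous. If $f\in C^{\al,\al/2}$, then $b$ is H\"older continuous, and Theorem \ref{thm1} c) shows that $Du$ is Lipschitz in the parabolic distance. Hence $b\in C^{\al,\al/2}$, and a second application gives $u\in C^{2+\al,1+\al/2}$ with $D^2u>0$. The same regularity follows for $v$.
\end{proof}

\end{document}
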